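# A short proof of the Lee–Huang–Yang lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Fournais–Solovej bound $e(\rho)\ge 4\pi a\rho^2\big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}-o(\sqrt{\rho a^3})\big)$ for dilute bosons with a non-negative, radial, compactly supported interaction of scattering length $a$. The error is a power of $\rho a^3$ and does not depend on the integral of the potential. The proof uses neither second quantization nor any estimate on condensation.

**Contents**

1. Introduction
2. Facts about the scattering length
3. Grand canonical problem on a torus
4. Strategy of the proof and choice of parameters
5. A priori bounds on the local particle number
6. The comparison function
7. Reduction to a classical energy
8. Control of the three-body term
9. The Bogolubov energy
10. Proof of the main estimate

Appendix A. The heat kernel

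## 1. Introduction

The purpose of this paper is to give a short, self-contained proof of the lower bound in the Lee–Huang–Yang (LHY) formula. The formula was predicted in [13] and is rooted in Bogolubov's theory [4]. It expresses the first two terms of the ground state energy density of a dilute Bose gas through the scattering length alone.

The first term is due to Dyson [8] as an upper bound and to Lieb and Yngvason [15] as a lower bound. The second term was obtained as an upper bound by Yau and Yin [21], and for larger classes of potentials in [3, 1, 2]. As a lower bound it is due to Fournais and Solovej, first for integrable potentials [10] and then in a generality that includes hard cores [11]; see [20] for an exposition. A route through Neumann boxes was found in [12]. The shortest proof known to us is [9], which combines the two methods and treats non-increasing potentials with range comparable to the scattering length. The papers [9, 12] also cover positive temperature, which we do not.

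These proofs localize to boxes slightly larger than the healing length and establish condensation there. The proof in [9] goes on to extract spectral gaps, symmetrize the interaction, make a $c$-number substitution, diagonalize a quadratic Hamiltonian, and control the terms cubic in creation and annihilation operators. None of these steps occurs below. We freeze all particles but one and complete two squares. This bounds the Hamiltonian below by a function of the positions, which we estimate by classical means.

Several of the ideas have earlier sources.

- Freezing the other particles, and Lemma 5.1, go back to [8, 15].
- The chemical potential and the completion of a square in the potential energy are taken from [10]. Squares in the kinetic energy are completed, in second quantized form, in [7, 6].
- Our comparison function is a truncated logarithm of the Jastrow function of Bogolubov and Zubarev [5]; see also [18].
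- Discarding a positive definite interaction at the cost of its self-energy is Onsager's device [16].
- Lemma 5.2 is a ground state analogue of Ruelle's bounds [19]. Related occupation bounds, also based on removing particles and reweighting the state, appear in [17].

We have not found the identity of Lemma 7.1 or the truncation argument of Lemma 9.1 in the literature.

To state the result, consider $N$ bosons in three dimensions with Hamiltonian
$$H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j).$$

**Assumption 1.1 (Potentials).** The function $v:\mathbb R^3\to[0,\infty]$ is measurable and radial, vanishes outside $B(0,R)$, and is not zero almost everywhere.

Its scattering length satisfies $0<a\le R$. Let $e(\rho)$ be the thermodynamic limit, at density $\rho$, of the Dirichlet ground state energy per volume. We use throughout that the ground state energy is the same with and without the bosonic symmetry constraint.

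**Theorem 1.2 (The LHY lower bound).** *There are universal constants $c,C>0$ such that, if $v$ satisfies Assumption 1.1, $\rho a^3<c$ and $R/a<(\rho a^3)^{-1/4}$, then*
$$e(\rho)\ge4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}-C(\rho a^3)^{\frac12+\frac1{100}}-C\rho aR^2\Big).\tag{1.1}$$

This contains the main theorem of [10], including its dependence on the potential. There, with $X=(\rho a^3)^{1/323}$ and $R/a\ll(\rho a^3)^{-1/4}$, the error relative to the LHY term is
$$C\Big(X^{1/5}+X^2a^{-1}\!\int v+(R/a)^2\sqrt{\rho a^3}\Big).$$
In (1.1) the first of these terms is smaller, the second is absent, and the third is the same.

## 2. Facts about the scattering length

We take the following facts from [14, Appendix C]. For $r>R$, the minimum of $\int_{B(0,r)}(|\nabla f|^2+\frac12vf^2)$ over $f$ equal to $1$ on the boundary is $4\pi a/(1-a/r)$.

The minimizers for $v_n=\min\{v,n\}$ are bounded in $H^1$. A weak limit and Fatou's lemma show that the scattering lengths of $v_n$ increase to $a$. Since $e(\rho)$ is monotone in $v$ and the constants in (1.1) are universal, we may assume that $v$ is bounded. By scaling we may also assume
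$$a=1,\qquad 1\le R<\rho^{-1/4}.$$

The scattering solution is $1-\omega$, where $\omega$ is radial, equals $1/|x|$ for $|x|\ge R$, and satisfies
$$-\Delta\omega=\tfrac12g,\qquad g:=v(1-\omega),\qquad\int g=8\pi,\qquad0\le\omega\le1.\tag{2.1}$$
Thus $\sigma:=g/(8\pi)$ is a radial probability density, and Newton's theorem gives
$$\omega=\sigma*|x|^{-1}\le\min\{1,|x|^{-1}\}.\tag{2.2}$$
The function $\lambda:=(|x|^{-1}-\omega)/(4\pi)$ is supported in $B(0,R)$, and
$$\sigma-\delta_0=\Delta\lambda,\qquad\|\lambda\|_1\le R^2/2.\tag{2.3}$$

## 3. Grand canonical problem on a torus

Let $\Lambda=\mathbb R^3/L\mathbb Z^3$ with $L=\rho^{-2}$. This is so large that localizing to it costs nothing at our precision. Integrable functions on $\mathbb R^3$ are periodized, without change of notation, when used on $\Lambda$. On $\Lambda$ the function $\omega$ will only be evaluated in $B(0,R)$. Let $E_N$ be the ground state energy of $H_N$ on $\Lambda^N$, with $E_0=0$.

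**Theorem 3.1.** *For $\rho$ smaller than a universal constant and all $N\ge0$,*
$$E_N-8\pi\rho N\ge-4\pi\rho^2L^3\Big(1-\frac{128}{15\sqrt\pi}\rho^{1/2}+C\rho^{\frac12+\frac1{100}}+C\rho R^2\Big).\tag{3.1}$$

*Proof of Theorem 1.2.* Put $\ell=L-2/\rho$. Choose $\vartheta$, supported in a cube of side $L-1/\rho$, whose translates $\vartheta_n=\vartheta(\cdot-n\ell)$, $n\in\mathbb Z^3$, satisfy $\sum\vartheta_n^2=1$ and $\sum|\nabla\vartheta_n|^2\le C\rho^2$.

Let $\Psi$ be a normalized $N$-particle state in a large box $\Omega$. By the IMS formula, its energy is at least the sum of the energies of the functions $\prod_i\vartheta_{n_i}(x_i)\Psi$, minus $C\rho^2N$. In each term we drop the interactions between particles with different labels $n_i$. Particles with a common label can be regarded as living on $\Lambda$, since $R<1/\rho$.

There are $(1+o(1))|\Omega|/\ell^3$ labels to consider. If $\mathcal E$ denotes the right side of (3.1), we obtain
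$$e(\rho)\ge8\pi\rho^2+\ell^{-3}\mathcal E-C\rho^3.$$
As $\ell=(1-2\rho)L$ and $R\ge1$, this is (1.1). ∎

## 4. Strategy of the proof and choice of parameters

For a configuration $X$ of points $x_j\in\Lambda$, put
$$\mu=\sum_j\delta_{x_j},\qquad\nu=\mu-\rho,\qquad h_X=-\Delta+\tfrac12v*\mu.$$
Let $X^{(i)}$ be $X$ with $x_i$ removed. A superscript $(i)$ on any quantity means that it is computed from $X^{(i)}$. Then $H_N=\sum_ih_i$, where $h_i$ is $h_{X^{(i)}}$ acting on the variable $x_i$.

We first explain the idea. For every real $W$ one has $-\Delta\ge\Delta W-|\nabla W|^2$. Apply this in each $h_i$, with $W=u*\mu^{(i)}$. The result is a sum of two-body terms and the three-body term $-\sum_i|\nabla W^{(i)}(x_i)|^2$. If this sum could be replaced by $-\rho\int|\nabla W|^2$, the whole expression would be quadratic in $\nu$. For Bogolubov's choice of $u$ the quadratic form vanishes, and the remaining diagonal terms give the LHY energy.

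Three modifications make this rigorous.

1. We complete the square in a way that averages $|\nabla W|^2$ over a length $\sqrt t$ containing many particles (Section 7).
2. We remove from $W$ the response to density fluctuations larger than a small threshold $M$. This makes $\nabla W$ small enough for the replacement above (Section 8), and it only improves the quadratic form (Section 9).
3. We keep a small multiple $\alpha$ of a positive quadratic form in $\nu$. It absorbs all error terms.

The parameters are
$$\varepsilon=\rho^{1/90},\quad\alpha=\rho^{1/95},\quad t_0=\rho^{-2/3},\quad t_1=\varepsilon^{10}\rho^{-1},\quad t=\varepsilon^2\rho^{-1},\quad M=\varepsilon^5\rho.$$
Thus $R^2\ll t_0\ll t_1\ll t\ll\rho^{-1}$ and $\varepsilon\ll\alpha$. We shall often use $\rho^{1/6}=\varepsilon^{15}$.

From now on $\rho$ is smaller than a universal constant, functions are real, and $C$ denotes universal constants. We write $f\lesssim f'$ for $f\le C|\log\rho|^Cf'$, and $\widetilde O(f')$ for a quantity whose absolute value is $\lesssim f'$. The heat semigroup is $P_s=e^{s\Delta}$, its kernel is $p_s$, and $\chi=p_t$. The elementary facts we need about them are in Appendix A.

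## 5. A priori bounds on the local particle number

**Lemma 5.1 (Dyson-type bound).** *There is a universal $c_0>0$ such that, for every $X$ and $R\le r\le\rho^{-1/2}$,*
$$h_X\ge c_0r^{-3}\,\mathbb 1(\operatorname{dist}(\cdot,X)\le r).$$

*Proof.* On $B=B(0,2r)$ consider the form $Q(f,\psi)=\int_B(\nabla f\cdot\nabla\psi+\frac12vf\psi)$, and let $\bar\psi$ be the mean of $\psi$ over $\partial B$. By (2.1), $Q(1-\omega,\psi)=4\pi\bar\psi$. In particular $Q(1-\omega,1-\omega)\le4\pi$, so the Cauchy–Schwarz inequality gives $Q(\psi,\psi)\ge4\pi\bar\psi^2$. By Poincaré's inequality and $r\ge1$,
$$\int_B\psi^2\le Cr^3\bar\psi^2+Cr^2\int_B|\nabla\psi|^2\le Cr^3Q(\psi,\psi).$$
Sum this over the balls of radius $2r$ centred at a maximal $r$-separated subset of $X$. They cover $\{\operatorname{dist}(\cdot,X)\le r\}$ and have bounded overlap. ∎

Call $x_i$ *$r$-isolated* if all other particles are at distance greater than $r$ from it. At most $CL^3/r^3$ particles are $r$-isolated. Taking $c_0r^{-3}=16\pi\rho$ in Lemma 5.1 therefore gives $E_N\ge16\pi\rho(N-C\rho L^3)$.

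Hence $E_N-8\pi\rho N$ attains its minimum. **We fix a minimizing $N$**, and we may assume $N\ge1$, since otherwise (3.1) is trivial. Then
$$N\le C\rho L^3,\qquad E_N-E_{N-k}\le8\pi\rho k\quad(0\le k\le N).\tag{5.1}$$
Let $\Psi>0$ be the normalized ground state, and define its correlation functions by
$$\varrho_k=\frac{N!}{(N-k)!}\int\Psi^2\,dx_{k+1}\cdots dx_N,$$
with $\varrho_k=0$ for $k>N$. The eigenvalue equation gives, for Lipschitz $F$,
$$\langle F\Psi,(H_N-E_N)F\Psi\rangle=\int|\nabla F|^2\Psi^2.\tag{5.2}$$

**Lemma 5.2 (Correlation functions).** *For $1\le k\le\rho^{-1/5}$ we have $\varrho_k\le(Ck\rho)^k$ everywhere.*

*Proof.* Let $k\le N$, fix $z_1,\dots,z_k$, and put $F=\prod_{i\le k}e^{-\sqrt\rho\,|x_i-z_i|}$, with distances taken on $\Lambda$. Let $H_{N-k}$ act on the last $N-k$ variables. Since $H_N\ge\sum_{i\le k}h_i+H_{N-k}$, (5.1) and (5.2) imply
$$\sum_{i\le k}\langle F\Psi,h_iF\Psi\rangle\le(8\pi+1)k\rho\,\|F\Psi\|^2.$$
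Apply Lemma 5.1 with $c_0r^{-3}=2(8\pi+1)k\rho$, which is allowed by the bound on $k$. It shows that at least half of the mass of $F^2\Psi^2$ lies on configurations in which $x_1,\dots,x_k$ are all $r$-isolated.

In any configuration, the sum of $e^{-2\sqrt\rho|x_j-z|}$ over the $r$-isolated particles is at most $C\rho^{-3/2}r^{-3}$. By the symmetry of $\Psi$,
$$\int F^2\varrho_k\le2\,(Ck\rho^{-1/2})^k.\tag{5.3}$$

Next, $v\ge0$ and the Trotter formula give the pointwise bound
$$\Psi=e^{sE_N}e^{-sH_N}\Psi\le e^{sE_N}\big(P_s^{\otimes k}\otimes e^{-sH_{N-k}}\big)\Psi.$$
Take the $L^2$ norm in the last $N-k$ variables and use (5.1) and Jensen's inequality. This gives $\varrho_k\le e^{16\pi k\rho s}P_s^{\otimes k}\varrho_k$. For $s=1/\rho$, (A.1) yields $\varrho_k(z_1,\dots,z_k)\le(C\rho^{3/2})^k\int F^2\varrho_k$, and (5.3) finishes the proof. ∎

Let $A=C_0|\log\rho|$, with the universal constant $C_0$ chosen in the next proof. Call $X$ *admissible* if $\|P_{t_0}\mu\|_\infty\le(A+1)\rho$. Subconfigurations of admissible configurations are admissible, and admissibility implies
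$$\|P_s\mu\|_\infty\lesssim\rho\qquad(s\ge t_0/2).\tag{5.4}$$

**Theorem 5.3 (A priori bounds).** *There is a normalized symmetric $\Phi$, supported on admissible configurations, such that*
$$\langle\Phi,H_N\Phi\rangle\le E_N+1\le C\rho^2L^3.\tag{5.5}$$
*Moreover, if $\mathbb E$ denotes expectation with respect to $\Phi^2$, then*
$$\mathbb E\sum_{i\ne j}F(x_i-x_j)\le C\rho^2L^3\|F\|_1\qquad\text{for all }F\ge0.\tag{5.6}$$

*Proof.* Divide $\Lambda$ into at most $8\rho L^3=8\rho^{-5}$ equal cubes of side between $\frac12\rho^{-1/3}$ and $\rho^{-1/3}$. By Lemma 5.2, the number $n$ of particles in one cube has $k$-th factorial moment at most $(Ck)^k$ under $\Psi^2$. Hence $n\ge C'k$ has probability at most $e^{-k}$, for a universal $C'$. Take $k=\lceil12|\log\rho|\rceil$.

The quantity $G(X)=\rho^{-1}\|P_{t_0}\mu\|_\infty$ is at most $C$ times the largest occupation number. For suitable $C_0$, the event $G>A$ therefore has probability at most $8\rho^7$. Also, $G$ has Lipschitz constant at most $C\rho^{1/3}\le1$ in each $x_i$.

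Put $\Theta=\min\{1,(A+1-G)_+\}$ and $\Phi=\Theta\Psi/\|\Theta\Psi\|$. Then $\Phi^2\le2\Psi^2$, so (5.6) follows from Lemma 5.2 with $k=2$. By (5.2) the energy of $\Phi$ exceeds $E_N$ by at most $16N\rho^7\le1$. The last inequality in (5.5) follows from (5.1). ∎

## 6. The comparison function

### 6.1 The Bogolubov kernel

Let $m$ be the probability measure
$$dm(\kappa)=\frac1{4\pi^2\rho}\sqrt{16\pi\rho-\kappa^2}\,d\kappa,\qquad0\le\kappa\le\sqrt{16\pi\rho}.$$
Elementary integration gives
$$\int\kappa^2dm=4\pi\rho,\qquad\int\kappa^3dm=4\pi\,\frac{128}{15\sqrt\pi}\,\rho^{3/2},\tag{6.1}$$
and, for $k\neq0$,
$$\widehat U(k):=4\pi\int\frac{dm(\kappa)}{k^2+\kappa^2}=\frac1{2\rho}\Big(\sqrt{1+16\pi\rho/k^2}-1\Big).$$
Let $U$ be the corresponding Fourier multiplier on $\Lambda$, with $U1=0$. Let $\Gamma$ be convolution with the probability density
$$\gamma(x)=\int\frac{\kappa^2e^{-\kappa|x|}}{4\pi|x|}\,dm(\kappa),\qquad\widehat\gamma(k)=\int\frac{\kappa^2\,dm(\kappa)}{k^2+\kappa^2}\le\frac C{1+k^2/\rho}.$$
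The explicit formula shows that $k^2\widehat U+\rho k^2\widehat U^2=4\pi$. Therefore
$$-\Delta U=4\pi(1-\Gamma),\qquad\rho k^2\widehat U(k)^2=4\pi\widehat\gamma(k)\quad(k\ne0).\tag{6.2}$$
The measure $\Delta\gamma$ has total variation at most $2\int\kappa^2dm=8\pi\rho$. By (2.3),
$$\|\gamma*\sigma-\gamma\|_1\le4\pi\rho R^2.\tag{6.3}$$
Finally, on non-zero modes,
$$U=4\pi\int_0^\infty\phi(s)P_s\,ds,\qquad\phi(s):=\int e^{-s\kappa^2}dm(\kappa).$$
Here $\phi(0)=1$, $0\le-\phi'\le16\pi\rho\phi$, and $\phi(s)\le C(\rho s)^{-1/2}$.

### 6.2 Definition of the function

Let $S$ be convolution with $\sigma$, and let $Z=P_{2t_0}(1-\Delta/\rho)^{-3/2}$. Both factors of $Z$ are convolutions with probability densities, and $0\le Z\le1$.

Given $X$, split the smoothed density fluctuation into a bounded part and an excess:
$$P_{t_1}\nu=\tau+\xi,\qquad\tau:=\max\{-M,\min\{M,P_{t_1}\nu\}\}.$$
Define
$$\beta=\alpha Z\nu+(1-\alpha Z)P_{t_1}\xi,\qquad W=U(S\nu-\beta),\tag{6.4}$$
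and
$$V=\Delta W+\tfrac12g*\mu,\qquad Y=|\nabla W|^2-\tfrac12(g\omega)*\mu.\tag{6.5}$$
By (6.2),
$$V=4\pi\big(\Gamma S\mu+(1-\Gamma)\beta\big).\tag{6.6}$$
All errors will be measured by
$$\mathcal F=q^2+\|\xi\|_2^2+\rho^{5/2}L^3,\qquad q^2:=\langle\nu,Z\nu\rangle.$$
Comparing Fourier multipliers, we find
$$\|P_s\nu\|_2^2\le C(\rho s)^{-3/2}q^2\qquad(2t_0\le s\le\rho^{-1}).\tag{6.7}$$
We write $W=W_0+W_1$, where
$$W_0=w*\mu,\qquad w=4\pi\int_0^{t_0}\phi(s)\,p_s*\sigma\,ds.$$
With $U_1=4\pi\int_{t_0}^\infty\phi(s)P_s\,ds$ on non-zero modes, we have
$$W_1=U_1S\nu-U\beta+\text{const}.\tag{6.8}$$

### 6.3 Estimates

**Lemma 6.1 (The short range part).** *We have $\|\nabla w\|_1\le C\rho^{-1/3}$, $|w-\omega|\le C\rho^{1/3}$ on $B(0,R)$, and*
$$\Big|\int\chi\,\big(|\nabla w|^2-\tfrac12g\omega\big)\Big|\le Ct^{-3/2}\rho^{1/3}.\tag{6.9}$$
*For admissible $X$ and $s\ge t_0$,*
$$0\le W_0\lesssim1,\qquad P_sW_0^2\lesssim\rho^{2/3},\qquad|\Delta W_0+\tfrac12g*\mu|\lesssim\rho.\tag{6.10}$$
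*For every $y\in\Lambda$,*
$$\mathbb E\sum_iW_0^{(i)}(x_i+y)^2\lesssim\rho^{5/3}L^3.\tag{6.11}$$

*Proof.* On $\mathbb R^3$ we have $4\pi\int_0^{t_0}p_s(x)\,ds\le|x|^{-1}e^{-|x|^2/(4t_0)}$. With (2.2) and $R^2\le t_0$, this gives, before periodization,
$$0\le w(x)\le C\min\{1,|x|^{-1}\}\,e^{-|x|^2/(8t_0)}.\tag{6.12}$$
Thus $\|w\|_1\le Ct_0$ and $\|w\|_2^2\le Ct_0^{1/2}$. Also $\|\nabla w\|_1\le C\int_0^{t_0}s^{-1/2}ds=C\rho^{-1/3}$.

On $\mathbb R^3$ we have $\omega=4\pi\int_0^\infty p_s*\sigma\,ds$, and $1-\phi(s)\le C\rho s$. Hence $|\omega-w|\le C\rho t_0^{1/2}+Ct_0^{-1/2}\le C\rho^{1/3}$. By (6.12), the periodic images are negligible on $B(0,R)$.

Integration by parts in $s$ shows that $\tilde g:=\Delta w+\frac12g$ satisfies
$$0\le\tilde g\le4\pi\,p_{t_0}*\sigma+16\pi\rho\,w.\tag{6.13}$$
The integral in (6.9) equals
$$\tfrac12\int w^2\Delta\chi-\int\chi w\tilde g+\tfrac12\int\chi g\,(w-\omega),$$
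and the preceding bounds estimate each term by $Ct^{-3/2}\rho^{1/3}$.

For admissible $X$, (6.12) gives $W_0\le Ct_0^{3/2}P_{2t_0}\mu\lesssim1$. Then (6.13) gives the last bound in (6.10). Applying Cauchy–Schwarz to the sum over particles and periodic images, we obtain
$$W_0^2\le C\big(t_0^{3/2}P_{2t_0}\mu\big)\,\eta*\mu\lesssim\eta*\mu,\qquad\eta(x):=|x|^{-2}e^{-|x|^2/(8t_0)}.$$
Since $\|\eta\|_1\le C\rho^{-1/3}$, the remaining claims follow from (5.4) and (5.6). ∎

**Lemma 6.2 (The long range part).** *For admissible $X$ and $0<s\le\rho^{-1}$,*
$$\|\nabla^2W_1\|_\infty+\|V\|_\infty\lesssim\rho,\tag{6.14}$$
$$\|\nabla W_1\|_\infty\lesssim\varepsilon^5\rho^{1/2},\tag{6.15}$$
$$\rho^2\langle W_1,(1-P_s)W_1\rangle\le C(\rho s)^{1/2}\mathcal F,\tag{6.16}$$
$$\|\nabla W_1\|_4^4\lesssim\varepsilon^5\mathcal F.\tag{6.17}$$

*Proof of (6.14).* By (5.4) and $|\xi|\le|P_{t_1}\nu|$, we can write $\beta=P_{t_0}\beta'$ with $|\beta'|\lesssim\rho$. Use $\|\nabla^2P_sf\|_\infty\le Cs^{-1}\|P_{s/2}f\|_\infty$ in (6.8) to get
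$$\|\nabla^2W_1\|_\infty\lesssim\rho\int_0^\infty\frac{\phi(s)}{s+t_0}\,ds\lesssim\rho.$$
The bound on $V$ now follows from (6.10).

*Proof of (6.15).* By (6.4),
$$S\nu-\beta=(S-1)\nu+(1-\alpha Z)\big((1-P_{2t_1})\nu+P_{t_1}\tau\big).$$
Use (2.3), the identity $1-P_{2t_1}=-\Delta\int_0^{2t_1}P_s\,ds$, and (6.2). They give
$$W_1=K*\mu+U(1-\alpha Z)P_{t_1}\tau,\qquad K=4\pi(1-\Gamma)\Big((1-\alpha Z)\int_0^{2t_1}p_s\,ds-\lambda\Big)-w.$$
Here $\|K\|_1\le Ct_1$, so $\|\nabla P_{t_1}K*\mu\|_\infty\lesssim\rho t_1^{1/2}$ by (5.4). By (A.1), the operator $\nabla U$ on $L^\infty$ has norm at most
$$C\int_0^\infty\phi(s)\min\{s^{-1/2},L^3s^{-2}\}\,ds\lesssim\rho^{-1/2}.$$
Since $|\tau|\le M$, we obtain $\|P_{t_1}\nabla W_1\|_\infty\lesssim\rho t_1^{1/2}+\rho^{-1/2}M$. By (6.14), also $\|(1-P_{t_1})\nabla W_1\|_\infty\lesssim\rho t_1^{1/2}$. All these terms equal $\varepsilon^5\rho^{1/2}$.

*Proof of (6.16).* Since $\phi$ decreases, $\widehat U_1\le e^{-t_0k^2}\widehat U$. By (6.8), for $k\ne0$,
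$$|\widehat W_1(k)|\le\widehat U(k)\big(2e^{-t_0k^2}|\widehat\nu(k)|+|\widehat\xi(k)|\big).$$
By (6.2),
$$\rho^2(1-e^{-sk^2})\widehat U(k)^2\le\frac{C\rho\min\{s,k^{-2}\}}{1+k^2/\rho}\le\frac{C(\rho s)^{1/2}}{(1+k^2/\rho)^{3/2}}.$$
Now sum over $k$.

*Proof of (6.17).* For smooth periodic $f$,
$$\int|\nabla f|^4=-\int f\operatorname{div}(|\nabla f|^2\nabla f)\le C\|\nabla^2f\|_\infty\|f\|_2\|\nabla f\|_4^2.$$
Apply this to $f=(1-P_{t_1})W_1$. By (6.14),
$$\|\nabla(1-P_{t_1})W_1\|_4^4\lesssim\rho^2\langle W_1,(1-P_{t_1})W_1\rangle.$$
For the other part, (6.15) gives
$$\|\nabla P_{t_1}W_1\|_4^4\lesssim\varepsilon^{10}\rho\,\|\nabla P_{t_1}W_1\|_2^2\le\varepsilon^{10}\rho\,t_1^{-1}\langle W_1,(1-P_{t_1})W_1\rangle.$$
The two right sides are equal, and (6.16) bounds them by $C\varepsilon^5\mathcal F$. ∎

**Lemma 6.3 (Removal of one particle).** *Put $d_i=W_1-W_1^{(i)}$. There is a function $b\ge0$, independent of $X$, such that*
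$$|\nabla d_i|\le b(\cdot-x_i),\qquad\|b\|_\infty\le C/t_0,\qquad\int\chi b\le C/t.\tag{6.18}$$
*For admissible $X$ with $N$ points,*
$$\sum_i\|\beta-\beta^{(i)}\|_\infty\lesssim\alpha\rho^{5/2}L^3+\varepsilon^5\mathcal F.\tag{6.19}$$

*Proof.* The excess $\xi$ is a non-decreasing, 1-Lipschitz function of $P_{t_1}\nu$. Hence
$$\beta-\beta^{(i)}=\alpha Z\delta_{x_i}+(1-\alpha Z)P_{t_1}(\xi-\xi^{(i)}),\qquad0\le\xi-\xi^{(i)}\le p_{t_1}(\cdot-x_i).\tag{6.20}$$
So $\beta-\beta^{(i)}=P_{t_0}f_i$, where $|f_i|\le\bar f(\cdot-x_i)$ for a fixed $\bar f$ with $\|\bar f\|_1\le2$. By (6.8) we may take
$$b=4\pi(\sigma+\bar f)*\int_{t_0}^\infty|\nabla p_s|\,ds.$$
By (A.1), $\|b\|_\infty\le C/t_0$ and $\int\chi b\le C\int_0^\infty\min\{t^{-3/2}s^{-1/2},s^{-2}\}\,ds\le C/t$.

For (6.19), summing the Fourier series gives $\|Z\delta_{x_i}\|_\infty\lesssim\rho^{3/2}$. With (5.1), this accounts for the first term. The second term of (6.20) has supremum at most $Ct_1^{-3/2}\|\xi-\xi^{(i)}\|_1$.

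Since $p_{t_1}\le M/2$, both $\xi$ and $\xi^{(i)}$ vanish where $|P_{t_1}\nu|\le M/2$. By (5.4), Chebyshev's inequality and (6.7),
$$t_1^{-3/2}\sum_i\|\xi-\xi^{(i)}\|_1\le t_1^{-3/2}\int_{\{|P_{t_1}\nu|>M/2\}}P_{t_1}\mu\lesssim\frac{\rho\,\|P_{t_1}\nu\|_2^2}{t_1^{3/2}M^2}\lesssim\varepsilon^{-40}\rho^{1/2}\mathcal F=\varepsilon^5\mathcal F.\qquad∎$$

## 7. Reduction to a classical energy

The next lemma is purely algebraic and holds for any $W\in C^1(\Lambda)$ with bounded Laplacian, if $V$ and $Y$ are defined by (6.5).

**Lemma 7.1 (Completion of the squares).** *For $\psi\in H^1(\Lambda)$,*
$$\langle\psi,h_X\psi\rangle\ge\int(V-P_tY)\,\psi^2+\mathcal T-\mathcal R,\tag{7.1}$$
*where*
$$\mathcal T=\iint\chi(x-z)\,|\nabla\psi(x)+\psi(z)\nabla W(x)|^2\,dx\,dz,$$
$$\mathcal R=\iint B(x,z)\,(\psi(x)-\psi(z))^2\,dx\,dz,\qquad B(x,z)=\chi(x-z)V(x)+\nabla\chi(x-z)\cdot\nabla W(x).$$

*Proof.* Consider, besides $\mathcal T$, the square
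$$\mathcal S=\frac12\sum_j\iint\chi(x-z)\,v(x-x_j)\big(\psi(x)-(1-\omega(x-x_j))\psi(z)\big)^2dx\,dz\ge0.$$
Expanding both squares gives
$$\langle\psi,h_X\psi\rangle-\mathcal T-\mathcal S=\int(P_t\psi)\big((g*\mu)\psi-2\nabla\psi\cdot\nabla W\big)-\int(P_t\psi^2)\big(Y+\tfrac12g*\mu\big).$$
After an integration by parts, the first integral on the right is $2\iint B(x,z)\psi(x)\psi(z)$. The marginals of $B$ are
$$\int B(x,z)\,dz=V(x),\qquad\int B(x,z)\,dx=P_t(V-\Delta W)(z)=\tfrac12P_t(g*\mu)(z).$$
Insert $2\psi(x)\psi(z)=\psi(x)^2+\psi(z)^2-(\psi(x)-\psi(z))^2$. The terms with $g*\mu$ cancel, and dropping $\mathcal S$ gives (7.1). ∎

**Theorem 7.2 (Classical lower bound).** *We have*
$$\langle\Phi,H_N\Phi\rangle\ge\mathbb E\sum_i\big(V^{(i)}-P_tY^{(i)}\big)(x_i)-\widetilde O(\varepsilon\,\mathbb E\mathcal F).$$

*Proof.* We first estimate $\mathcal R$ for a fixed admissible configuration. As in Appendix A, let $\operatorname{Var}_zf=P_tf^2(z)-(P_tf(z))^2$, and put
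$$D=\int\operatorname{Var}_z\psi\,dz=\frac12\iint p_{2t}(x-z)(\psi(x)-\psi(z))^2\,dx\,dz.$$
By (6.14), (6.15) and (A.1), the part $\chi V+\nabla\chi\cdot\nabla W_1$ of $B$ is $\lesssim\rho\,p_{2t}(x-z)$ in absolute value. It contributes $\widetilde O(\rho D)$ to $\mathcal R$.

Integrating by parts in $x$, we see that the part $\nabla\chi\cdot\nabla W_0$ contributes
$$-\iint W_0(x)\,\Delta\chi(x-z)\,(\psi(x)-\psi(z))^2\,dx\,dz+2\int W_0\,\nabla\psi\cdot\nabla P_t\psi.$$
By (A.1) and Cauchy–Schwarz, the first term is at most
$$Ct^{-1}D^{1/2}\Big(\int(W_0^2+P_{2t}W_0^2)\psi^2\Big)^{1/2}.$$
For the second term, (A.2), (A.3) and (6.10) give $\|W_0\nabla P_t\psi\|_2^2\lesssim t^{-1}\rho^{2/3}D$. Using (6.10) once more, we arrive at
$$|\mathcal R|\lesssim\rho D+\varepsilon^{-4}\rho\int(W_0^2+\rho^{2/3})\psi^2+\varepsilon^{-2}\rho^{2/3}\|\nabla\psi\|_2^2.$$

To bound $D$, apply the Poincaré inequality (A.2), for each $z$, to $x\mapsto\psi(x)+\psi(z)W(x)$. This gives
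$$D\le4t\,\mathcal T+2\int\psi(z)^2\operatorname{Var}_zW\,dz.$$
Since $\rho t=\varepsilon^2$, the resulting multiple of $\mathcal T$ is absorbed by the term $\mathcal T$ in (7.1).

Now take the configuration $X^{(i)}$, and let $\psi$ be $\Phi$ as a function of $x_i$. Integrate over the other variables and sum over $i$. By (6.11), (5.1) and (5.5), the total error is
$$\lesssim\varepsilon^{-4}\rho^{8/3}L^3+\rho\,\mathbb E\sum_i\operatorname{Var}_{x_i}W^{(i)}.$$
The first term is at most $\varepsilon^{11}\mathbb E\mathcal F$.

In the second, write $W^{(i)}=W_0^{(i)}-d_i+W_1$. By (6.10), $\operatorname{Var}_{x_i}W_0^{(i)}\lesssim\rho^{2/3}$. By (A.2) and (6.18), $\operatorname{Var}_{x_i}d_i\le2t\int\chi b^2\le C\rho^{2/3}$. These two terms contribute $\widetilde O(\rho^{8/3}L^3)$. Finally, (A.3), (5.4) and (6.16) give
$$\rho\sum_i\operatorname{Var}_{x_i}W_1\lesssim\rho^2\langle W_1,(1-P_{2t})W_1\rangle\le C\varepsilon\mathcal F.\qquad∎$$

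## 8. Control of the three-body term

**Theorem 8.1.** *We have*
$$\mathbb E\sum_i(P_tY^{(i)})(x_i)\le\rho\,\mathbb E\int Y+\widetilde O(\varepsilon\,\mathbb E\mathcal F).$$

*Proof.* Write $w_i=w(\cdot-x_i)$, and define $g_i$ and $\omega_i$ likewise.

*Step 1: replacing $Y^{(i)}$ by $Y$.* Since $W=W^{(i)}+w_i+d_i$,
$$Y^{(i)}-Y\le-\big(|\nabla w_i|^2-\tfrac12g_i\omega_i\big)+2|\nabla w_i||\nabla d_i|+2\big(|\nabla w_i|+|\nabla d_i|\big)|\nabla W^{(i)}|.$$
Integrate against $\chi(\cdot-x_i)$ and sum over $i$. By Lemma 6.1 and (6.18), the first two terms contribute at most $CNt^{-3/2}\rho^{1/3}\le\varepsilon\mathcal F$.

For the last term, we have $\int\chi(|\nabla w|+b)\le C/t$. By (6.15) and (5.6), uniformly in $y$,
$$\mathbb E\sum_i|\nabla W^{(i)}(x_i+y)|\lesssim N\varepsilon^5\rho^{1/2}+\rho^2L^3\|\nabla w\|_1\lesssim\varepsilon^5\rho^{3/2}L^3.$$
So this term contributes $\widetilde O(\varepsilon^3\rho^{5/2}L^3)$ in expectation.

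*Step 2: replacing the sum by an integral.* With $\theta=P_t\nu$,
$$\sum_i(P_tY)(x_i)=\rho\int Y+\int\theta Y.$$
Integrate by parts and use $\Delta W_0=V-\Delta W_1-\frac12g*\mu$ to obtain
$$\begin{aligned}\int\theta Y={}&\int\theta|\nabla W_1|^2+\int W_0\Big(\tfrac12W_0\Delta\theta-2\nabla\theta\cdot\nabla W_1-\theta(V+\Delta W_1)\Big)\\&+\frac12\sum_j\int\theta\,g_j\,(W_0-\omega_j).\end{aligned}\tag{8.1}$$
By (6.7), for $n=0,1,2$,
$$t^{n/2}\|\nabla^n\theta\|_2\le C\|P_{t/2}\nu\|_2\le C\varepsilon^{-3/2}\mathcal F^{1/2}.$$

By (6.17), the first term in (8.1) is at most $\|\theta\|_2\|\nabla W_1\|_4^2\lesssim\varepsilon\mathcal F$.

By (6.10), (6.14) and (6.15), the second term is
$$\lesssim\|W_0\|_2\,t^{-1}\varepsilon^{-3/2}\mathcal F^{1/2}\lesssim\varepsilon^{-7/2}\rho^{4/3}L^{3/2}\mathcal F^{1/2}\le\varepsilon^4\mathcal F.$$

In the third term we use Cauchy–Schwarz. Since $\theta^2\le P_{t/2}(P_{t/2}\nu)^2$, (5.4) gives $\int\theta^2\,g*\mu\lesssim\rho\,\varepsilon^{-3}\mathcal F$. Since $W_0-\omega_j=W_0^{(j)}+(w_j-\omega_j)$, Lemma 6.1 gives
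$$\mathbb E\sum_j\int g_j(W_0-\omega_j)^2\lesssim\rho^{5/3}L^3.$$
The expectation of the third term is therefore $\widetilde O(\varepsilon^6\mathbb E\mathcal F)$. ∎

## 9. The Bogolubov energy

The following lemma shows that the correction $\beta$ in (6.4) increases the quadratic part of the energy.

**Lemma 9.1 (Gain from the truncation).** *For every $X$,*
$$\mathcal G:=\langle\nu,(1-\Gamma)\beta\rangle+2\langle S\nu,\Gamma\beta\rangle-\langle\beta,\Gamma\beta\rangle\ge\frac\alpha2\big(q^2+\|\xi\|_2^2\big).$$

*Proof.* Where $\xi\ne0$ we have $\tau=M\operatorname{sgn}\xi$. Since $\gamma$ is a probability density, $|\Gamma\tau|\le M$ everywhere. Hence $\xi\,(\tau+\Gamma\tau)\ge0$ pointwise, and
$$\langle P_{t_1}\nu,(1+\Gamma)\xi\rangle\ge\|\xi\|_2^2+\langle\xi,\Gamma\xi\rangle.\tag{9.1}$$

Write $\mathcal G=\langle\nu,(1+\Gamma+T)\beta\rangle-\langle\beta,\Gamma\beta\rangle$, where $T=2\Gamma(S-1)$. By (6.3), $\|T\|\le8\pi\rho^{1/2}$, and so $\|TP_{t_1}\nu\|_2\le\alpha q$ by (6.7). All operators involved are Fourier multipliers. Inserting $\beta=\alpha Z\nu+P_{t_1}\xi-\alpha ZP_{t_1}\xi$ and using (9.1), we get
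$$\langle\nu,(1+\Gamma+T)\beta\rangle\ge\tfrac34\alpha q^2+\|\xi\|_2^2+\langle\xi,\Gamma\xi\rangle-4\alpha q\|\xi\|_2.$$
On the other hand,
$$\langle\beta,\Gamma\beta\rangle\le\big(\alpha q+\|\Gamma^{1/2}\xi\|_2\big)^2\le\alpha^2q^2+2\alpha q\|\xi\|_2+\langle\xi,\Gamma\xi\rangle.$$
Thus $\mathcal G\ge(\frac34\alpha-\alpha^2)q^2+\|\xi\|_2^2-6\alpha q\|\xi\|_2$. This implies the claim because $\alpha$ is small. ∎

**Theorem 9.2.** *We have*
$$\begin{aligned}\mathbb E\Big[\sum_iV^{(i)}(x_i)-\rho\int Y\Big]-8\pi\rho N\ge{}&-4\pi\rho^2L^3\Big(1-\frac{128}{15\sqrt\pi}\rho^{1/2}+C\rho R^2\Big)\\&+2\pi\alpha\,\mathbb E\mathcal F-\widetilde O\big(\alpha\rho^{5/2}L^3+\varepsilon\,\mathbb E\mathcal F\big).\end{aligned}$$

*Proof.* By (6.6), (6.19) and $(1-\Gamma)1=0$,
$$\frac1{4\pi}\sum_iV^{(i)}(x_i)=\sum_{i\ne j}(\gamma*\sigma)(x_i-x_j)+\langle\nu,(1-\Gamma)\beta\rangle+\widetilde O\big(\alpha\rho^{5/2}L^3+\varepsilon\mathcal F\big).$$
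By (6.3) and (5.6), replacing $\gamma*\sigma$ by $\gamma*\sigma*\sigma$ changes the expectation by at most $C\rho^3R^2L^3$. After this replacement the pair sum is
$$\langle S\nu,\Gamma S\nu\rangle+2\rho N-\rho^2L^3-N(\gamma*\sigma*\sigma)(0).$$
By (6.2),
$$\frac\rho{4\pi}\int Y\le\langle S\nu-\beta,\Gamma(S\nu-\beta)\rangle-\rho N\int\sigma\omega.$$
The terms $\langle S\nu,\Gamma S\nu\rangle$ cancel. Up to the errors just listed, the left side in the theorem is therefore at least
$$-4\pi\rho^2L^3+4\pi\,\mathbb E\mathcal G+NI,\qquad I:=4\pi\rho\int\sigma\omega-4\pi(\gamma*\sigma*\sigma)(0).$$

It remains to compute $I$. The probability density $\sigma*\sigma$ is supported in $B(0,2R)$. On this ball the periodic images of $\gamma$ contribute at most $CL^{-3}$, because $\sum_{n\in\mathbb Z^3\setminus\{0\}}|n|^{-1}e^{-y|n|}\le Cy^{-2}$ for $y>0$. By (2.2) and (6.1),
$$I\ge\iint(\sigma*\sigma)(x)\,\kappa^2\,\frac{1-e^{-\kappa|x|}}{|x|}\,dm(\kappa)\,dx-CL^{-3}\ge\int\kappa^3dm-CR\rho^2.$$
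The zero mode of $\nu$ gives $|N-\rho L^3|\le L^{3/2}q$. Using (6.1) and (5.1), we conclude that
$$NI\ge4\pi\rho^2L^3\,\frac{128}{15\sqrt\pi}\rho^{1/2}-C\rho^{1/4}\mathcal F-CR\rho^3L^3.$$
Finally, Lemma 9.1 gives $4\pi\mathcal G\ge2\pi\alpha(\mathcal F-\rho^{5/2}L^3)$. ∎

## 10. Proof of the main estimate

*Proof of Theorem 3.1.* It suffices to consider the minimizing $N$ fixed in Section 5. Combining (5.5) with Theorems 7.2, 8.1 and 9.2 gives
$$\begin{aligned}E_N+1-8\pi\rho N\ge{}&-4\pi\rho^2L^3\Big(1-\frac{128}{15\sqrt\pi}\rho^{1/2}+C\rho R^2\Big)\\&+\big(2\pi\alpha-\widetilde O(\varepsilon)\big)\mathbb E\mathcal F-\widetilde O(\alpha\rho^{5/2}L^3).\end{aligned}$$
Since $\varepsilon=\rho^{1/90}$ and $\alpha=\rho^{1/95}$, the coefficient of $\mathbb E\mathcal F$ is positive for small $\rho$, and we drop that term. Moreover, $\widetilde O(\alpha)\le C\rho^{1/100}$ and $1\le\rho^3L^3$. This proves (3.1), and with it Theorem 1.2. ∎

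## Appendix A. The heat kernel

On $\Lambda$, for $s>0$ and $n=0,1,2$,
$$|\nabla^np_s|\le Cs^{-n/2}p_{2s},\qquad\|\nabla p_s\|_\infty\le Cs^{-2},\qquad p_s(x)\le Cs^{-3/2}e^{-2|x|/\sqrt s}\ \ \text{if }s\le L^2.\tag{A.1}$$
The first and third bounds follow by periodizing the corresponding bounds on $\mathbb R^3$. The second follows from the Fourier series.

**Lemma A.1.** *Let $f\in H^1(\Lambda)$ and $\operatorname{Var}_zf=P_tf^2(z)-(P_tf(z))^2$. Then*
$$2t\,|\nabla P_tf(z)|^2\le\operatorname{Var}_zf\le2t\,P_t|\nabla f|^2(z).\tag{A.2}$$
*For every finite positive measure $\varsigma$ on $\Lambda$,*
$$\int\operatorname{Var}_zf\,d\varsigma(z)\le\|P_{t/2}\varsigma\|_\infty\,\langle f,(1-P_{2t})f\rangle,\tag{A.3}$$
*with equality for Lebesgue measure.*

*Proof.* Differentiating $P_s(P_{t-s}f)^2$ in $s$ gives
$$\operatorname{Var}f=2\int_0^tP_s|\nabla P_{t-s}f|^2\,ds.$$
By Jensen's inequality the integrand lies between $|\nabla P_tf|^2$ and $P_t|\nabla f|^2$. This proves (A.2).

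For (A.3), regard $f$ as a periodic function on $\mathbb R^3$, where
$$p_t(x-z)\,p_t(y-z)=p_{2t}(x-y)\,p_{t/2}\big(\tfrac{x+y}2-z\big).$$
Insert this in $\operatorname{Var}_zf=\frac12\iint p_t(x-z)p_t(y-z)(f(x)-f(y))^2\,dx\,dy$. The left side of (A.3) becomes
$$\frac12\int_{\mathbb R^3}p_{2t}(y)\int_\Lambda(P_{t/2}\varsigma)(x)\,\big(f(x+y/2)-f(x-y/2)\big)^2\,dx\,dy.$$
With $P_{t/2}\varsigma$ replaced by $1$, this equals $\langle f,(1-P_{2t})f\rangle$. ∎
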